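# An area law for gapped two-dimensional lattice Hamiltonians with unbounded interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the entanglement area law for interacting bosons on the square lattice. The interactions have finite range and may grow like any power of the occupation numbers. We assume a unique ground state, a spectral gap of the full Hamiltonian, and uniformly bounded ground-state moments of the occupation numbers. No coupling constant has to be small, and neither frustration-freeness nor translation invariance is needed. It follows that the repulsive Bose–Hubbard model, the lattice $\phi^4$ model, and confining anharmonic crystals with even polynomial potentials obey the area law whenever they are gapped.

The proof optimizes a product of positive operators on nested regions and cancels most of its energy cost by a local counterterm. For spin systems on a square, it also gives a proof of the recent two-dimensional area law that uses a single copy of the system.

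## 1 Introduction

In [DFP], Del Vecchio, Fröhlich and Pizzo showed that a lattice of gapped oscillators remains gapped when weak unbounded interactions are switched on; see also [Y]. They construct the ground state from a product vector by local conjugations, a method confined to weak coupling. In this paper we ask how much of this nearly product structure follows from the gap alone. The standard form of the question is the *area law conjecture*: the entanglement entropy of a region should be bounded by a constant times the size of its boundary.

For spin chains the conjecture was proved by Hastings [H]. In two dimensions, Anshu, Arad and Gosset [AAG] obtained an almost linear bound for locally gapped, frustration-free spin systems. The area law for general gapped two-dimensional spin systems was recently proved in [OA]. For bosons it is known for harmonic lattices [CEPD] and for interacting systems in one dimension [ATBSW, KK]. Kim and Kuwahara [KK] leave open the case of interacting bosons in higher dimensions. We settle it in dimension two.

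The result does not follow from [OA] by truncation. The cutoff on the occupation numbers has to grow with the region, while the constant in [OA] depends on the local dimension and the interaction norms. We obtain a first sub-volume bound in which the cutoff does not enter, and organize the rest of the proof so that it tolerates a small power of the size of the region as a cutoff.

Several ingredients are taken from [OA]:

- optimized filters on nested regions, with the resulting spectral tail and sub-volume bounds for spins;
- positive constraints built from Kitaev's filter [K];
- randomized boundaries, and the use of the resolvent identity of [CV];
- a trial state with an auxiliary entangled pair;
- the final cancellation between two families of regions.

The central estimate, on the mutual information across a thin collar, is proved differently. In [OA] it uses many copies of the system, Schur–Weyl duality and operator geometric means, and is followed by an amplification step. We use one copy. A determinant functional, akin to Gurvits' capacity [G], handles the auxiliary system. A local counterterm removes the energy due to short-range entanglement. It solves a first-order equation of Lie–Schwinger type by the filtering method of [HW].

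### 1.1 Lattice boson Hamiltonians in two dimensions

With each $x\in\mathbb Z^2$ we associate a Hilbert space with a finite or countable orthonormal basis $e_1,e_2,\dots$. Outside a finite set $\Lambda$ this space is one-dimensional. Put $N_xe_n=ne_n$ and $N_X=\prod_{x\in X}N_x$. Let $\mathcal S$ be the common domain of all powers of $N_\Lambda$. We consider
$$H=\sum_xV_x,$$
a finite sum in which $V_x$ is a symmetric form on $\mathcal S$ supported on the plaquette $\square_x=x+\{0,1\}^2$. Any finite range reduces to this case by grouping sites. We assume:

**(A1)** $\|N_{\square_x}^{-p}V_xN_{\square_x}^{-p}\|\le J$ for all $x$, with some integer $p\ge1$.

**(A2)** There is a unit vector $\Omega\in\mathcal S$ such that, with $E=\langle\Omega,H\Omega\rangle$ and some $\gamma>0$,
$$H-E\ge\gamma\,(1-|\Omega\rangle\langle\Omega|)\quad\text{on }\mathcal S .$$

**(A3)** $\langle\Omega,N_x^k\Omega\rangle\le m_k<\infty$ for all $x$ and $k$.

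We call $p,J,\gamma,(m_k)$ the *data*. Some hypothesis like (A3) is necessary, because $H=1-|\Omega\rangle\langle\Omega|$ on two oscillators allows infinite entanglement.

### 1.2 Main result

Let $S(A)$ be the von Neumann entropy of the restriction of $\Omega$ to $A$. Let $\partial A$ be the set of bonds of $\mathbb Z^2$ with exactly one endpoint in $A$. We prove the following (see Theorem 3.2).

**Theorem.** *Assume (A1)–(A3). There is a constant $C$, depending only on the data, such that*
$$S(A)\le C\,|\partial A|$$
*for every finite $A\subset\mathbb Z^2$.*

If $\Lambda$ is a square, it suffices to count the bonds inside $\Lambda$. Indeed, either their number is comparable to the side of $\Lambda$, or some row and some column are uncut. In the second case, apply the theorem to whichever of $A$ and $\Lambda\setminus A$ misses them.

The theorem covers the following models, with bounded and possibly site-dependent coefficients.

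1. The Bose–Hubbard model on Fock space,
$$H=\sum_x(U_xn_x^2-\mu_xn_x)+\sum_{\langle xy\rangle}(t_{xy}b_x^*b_y+\text{h.c.}),\qquad U_x\ge U>0 .$$
2. The crystals $H=\sum_x(-\partial_{q_x}^2+v_x(q))$, where the $v_x$ are even local polynomials of bounded degree and $\sum_xv_x$ grows at least quadratically. These include the $\phi^4$ model of [DFP] at any coupling.

For both, (A1) is clear and (A3) follows from (A2); see [KK] and Appendix A. The gap is therefore the only hypothesis left.

We prove nothing in dimension three or higher. We also do not treat the arbitrary induced subgraphs, with their intrinsic boundaries, that [OA] allows for spins.

**Organization of the paper.** In Sect. 2 we describe the filtering scheme and prove a sub-volume bound. Sect. 3 contains the main technical result, Theorem 3.1, and derives the area law from it. Some technical lemmas are deferred to Sect. 4. Appendix A verifies (A3) for the examples.

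**Notation.**

1) Constants $C,c$ depend only on the data. The length $r$ is large, and a quantity is *negligible* if it is $\mathcal O(r^{-n})$ for every $n$.

2) $X^{+t}$ is the set of sites within sup-distance $t$ of $X$. Juxtaposition of disjoint sets denotes their union. A set $U$ *splits* $X$ if $X$ meets both $U$ and $U^c$.

3) Marginals of a unit vector $\phi$ are written $\rho_U$. Their powers and logarithms are taken on their supports. We use $f(\rho_U)\phi=f(\rho_{U^c})\phi$ without comment. Conditional entropy and mutual information are written $S(X|Y)$ and $I(X:Y)$. Unless stated otherwise, entropies refer to $\Omega$.

4) $s(r)$ is the supremum of $S(T)$ over rectangles with sides at most $r$. By (A3), $S(X)\le C|X|$, so $s(r)$ is finite.

5) $D=r^{2/3}$ and $\zeta=\exp(-r^{1/10})$.

## 2 The Filtering Scheme

### 2.1 Removal of the large fields

**Lemma 2.1.** *Fix $c>0$, let $M=r^c$, and let $\mathcal B$ be a set of at most $r^3$ sites. There is a compression $H_1$ of $H$ to a finite-dimensional tensor product, with $N_x\le M$ for $x\in\mathcal B$, that has the following properties.*

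- *Its ground state $\Omega_1$ differs from $\Omega$ by a negligible vector.*
- *Its gap is at least $\gamma$ minus a negligible amount.*
- *$|S(X)_{\Omega_1}-S(X)|\le1$ for all $X\subseteq\mathcal B$.*

*Proof.* Let $Q$ project onto $N_x\le M$ for all $x\in\mathcal B$. By (A3), $\|(1-Q)\Omega\|$ is negligible. So is
$$\|N_{\square_x}^p(1-Q)\Omega\|\le\|N_{\square_x}^{2p}\Omega\|^{1/2}\|(1-Q)\Omega\|^{1/2}.$$
By (A2), $(H-E)\Omega=0$ in the sense of forms. Hence
$$\langle Q\Omega,(H-E)Q\Omega\rangle=-\sum_{\square_x\cap\mathcal B\ne\emptyset}\langle Q\Omega,V_x(1-Q)\Omega\rangle ,$$
which is negligible by (A1). Since $\Omega\in\mathcal S$, these estimates survive if we also truncate the other sites at a sufficiently high level. The first two assertions follow from (A2) and the min-max principle.

For the third we use Winter's continuity bound [W, Lemma 15]. It implies that states on $X$ with mean occupation at most $C|X|$ and trace distance $\delta$ have entropies differing by at most $C|X|\sqrt\delta$. $\square$

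We keep the letter $V_x$ for the compressed terms and write $E_1$ for the ground-state energy of $H_1$. Terms inside $\mathcal B$ have norm at most $JM^{8p}$. No norm bound is used for the others.

### 2.2 Optimal filters

All spaces are now finite-dimensional. Fix a vector $\Psi\ne0$, nested sets $U_1\subset\dots\subset U_m$ and weights $a_j>0$. Add two auxiliary copies $\mathsf R,\mathsf R'$ of $\mathbb C^R$, and put $\hat U_j=\mathsf RU_j$. For density matrices $\sigma_j$ on $\hat U_j$, define
$$L=\sigma_m^{a_m}\cdots\sigma_1^{a_1},\qquad \Gamma u=L(u\otimes\Psi)\quad(u\in\mathbb C^R),$$
$$F_\varepsilon=\frac1R\log\det\Gamma^*\Gamma+2\varepsilon\sum_ja_j\log\det\sigma_j .\tag{2.1}$$
For $R=1$ the first term is $\log\|L\Psi\|^2$.

For $\varepsilon>0$ the maximum $\Phi$ of $F_\varepsilon$ is attained at invertible $\sigma_j$. We always let $\varepsilon\to0$ with everything else fixed, and write $o(1)$ for errors that vanish in this limit. By continuity, $\Phi\ge F_0-o(1)$ for any trial matrices, invertible or not.

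With a maximizer we associate the *optimal state*
$$\phi=R^{-1/2}\sum_{k=1}^R\Gamma(\Gamma^*\Gamma)^{-1/2}e_k\otimes e_k .$$
This is a unit vector of the form $L(\Psi\otimes\xi)$, with $\xi$ a vector on $\mathsf{RR}'$. Its marginal on $\mathsf R'$ is maximally mixed. We write
$$\langle O\rangle=\langle\phi,O\phi\rangle,\qquad\langle\!\langle O\rangle\!\rangle=\langle\phi,LOL^{-1}\phi\rangle .$$

**Lemma 2.2.**

*(i) $\sigma_j$ is proportional to $\rho_{\hat U_j}+\varepsilon$.*

*(ii) In $\langle\!\langle O\rangle\!\rangle$ one may delete every filter whose set does not split the support of $O$.*

*(iii) If $\tilde H\Psi=\tilde E\Psi$ for a lattice operator $\tilde H$, not necessarily self-adjoint, then $\langle\!\langle\tilde H\rangle\!\rangle=\tilde E$.*

*Proof.* If $\sigma_k$ commutes with $\rho_{\hat U_k}$, then
$$\langle\sigma_k^{a_k}O\sigma_k^{-a_k}\rangle=\langle O\rangle\quad\text{for $O$ supported in }\hat U_k .\tag{2.2}$$
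A variation $\delta\Gamma=Y\Gamma$ changes the first term of (2.1) by $2\operatorname{Re}\langle Y\rangle$.

Assume (i) for all indices above $j$, and write $\rho=\rho_{\hat U_j}$ and $L_j=\sigma_j^{a_j}$. By (2.2), varying $\sigma_j$ changes that term by $2\operatorname{Re}\operatorname{Tr}(\rho\,\delta L_jL_j^{-1})$. Stationarity under unitary conjugations of $\sigma_j$ says that $L_j^{-1}\rho L_j$ is self-adjoint. Thus $\rho$ commutes with $L_j^2$, and hence with $\sigma_j$. Varying the eigenvalues in a common eigenbasis then gives (i).

For (ii), the filters disjoint from the support commute with $O$, and those containing it are removed by (2.2). Statement (iii) holds because $L\tilde HL^{-1}\phi=\tilde E\phi$. $\square$

### 2.3 Entropy of squares: a sub-volume bound

**Proposition 2.3.** *There are an integer $K\ge3$ and $\theta\in(0,1)$, depending only on the data, such that $S(B)\le C\ell^{2-\theta}$ for every square $B$ whose side $\ell$ is a power of $K$.*

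*Proof.* Let $K$ be large and odd. Let $T$ be a square of side $r$, and put $U_j=T^{+j}$ for $j\le m=(K-1)r/2$. Choose
$$a_j=\frac{c_K}{r+j},\qquad\sum_ja_j=1,$$
so that $c_K\le C/\log K$. Apply Lemma 2.1 on $U_m^{+1}$ with $M=r^{1/(100p)}$.

Each plaquette is split by at most one $U_j$. Let $a(x)$ be the corresponding weight, or zero if there is none. Then $\sum_xa(x)^2\le Cc_K$. With $\nu=32p+36$, let $\Psi$ be a normalized ground state of
$$\tilde H=H_1+\sum_xa(x)^2\sum_{y\in\square_x}N_y^\nu .$$
By (A3), its energy is at most $E_1+Cc_K$.

Let $\Phi_n$ and $\phi$ be the maximum and the optimal state for the first $n$ filters, with $R=1$. Put $\mu_x=\sum_{y\in\square_x}\langle N_y^\nu\rangle$. Lemmas 2.2 and 4.1(b) give
$$E_1+Cc_K\ge\operatorname{Re}\langle\!\langle\tilde H\rangle\!\rangle\ge\langle H_1\rangle+\sum_xa(x)^2\big(\mu_x-C\mu_x^{1/4}\big)\ge\langle H_1\rangle-Cc_K .$$
These constants depend neither on $M$ nor on $K$. We fix $K$ so that the gap forces $|\langle\phi,\Omega_1\rangle|\ge0.9$ for every $n$. This includes $n=0$, where $\phi=\Psi$.

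Lemma 4.2 applies to $\Omega_1$ and the sets $T$, $U_j$ and $U_j\setminus T$. Until (2.3), entropies refer to $\Omega_1$.

*Upper bound.* The eigenvalues of $\sigma_n$ above $e^{-S(U_n)+D}$ span a space of dimension at most $e^{S(U_n)-D}$. By Lemma 4.2(ii), the component of $\phi$ outside this space has norm at least $1/2$. Dropping the last filter therefore gives
$$\Phi_{n-1}\ge\Phi_n+\log\|\sigma_n^{-a_n}\phi\|^2\ge\Phi_n+2a_n(S(U_n)-D)-\log4 .$$
Since $\Phi_0=0$, we obtain $\Phi_m\le-2\sum_ja_jS(U_j)+Cr$.

*Lower bound.* Let $\Pi_T$ and $\Pi_j$ be the projections of Lemma 4.2(i) for $T$ and $U_j\setminus T$. Then $\|\Pi_T\Pi_m\cdots\Pi_1\Psi\|\ge1/2$. Hence some unit vector $t$ on $T$ satisfies
$$\big\|\,|t\rangle\langle t|\,\Pi_m\cdots\Pi_1\Psi\big\|^2\ge\tfrac14e^{-S(T)-D}.$$
The trial matrices $\sigma_j=|t\rangle\langle t|\otimes\Pi_j/\operatorname{Tr}\Pi_j$ give
$$\Phi_m\ge-S(T)-2\sum_ja_jS(U_j\setminus T)-CD .$$

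Comparing the two bounds and using strong subadditivity, we get
$$S(T\,|\,U_m\setminus T)\le\sum_ja_jS(T\,|\,U_j\setminus T)\le\tfrac12S(T)+Cr .\tag{2.3}$$
By Lemma 2.1 the same holds for $\Omega$. The set $U_m\setminus T$ consists of $K^2-1$ squares of side $r$. So the supremum $s_0(r)$ of the entropies of such squares satisfies
$$s_0(Kr)\le(K^2-\tfrac12)\,s_0(r)+Cr .$$
Iteration proves the claim, with $K^{2-\theta}=K^2-\frac12$. $\square$

## 3 Control of the mutual information across a thin collar

Filters of total weight one, spread over a collar of length $r$ and width $w$, cost an energy of order $r/w$. For $w\ll r$ this exceeds the gap. We show that Proposition 2.3 makes almost all of this cost local, so that a counterterm can cancel it.

**Theorem 3.1.** *There is $\kappa>0$, depending only on the data, such that every rectangle $T$ with sides at most $r$ satisfies*
$$I\big(T:(T^{+w})^c\big)\le Cr^{-\kappa}\big(s(r)+r\big),\qquad w=r^{1-\kappa}.$$

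*Proof.* We may assume that $r$ is large. Let $\alpha>0$ be small, and put $\kappa=\alpha\theta/20$. Let $\ell_0$ and $\ell$ be the largest powers of $K$ not exceeding $r^\kappa$ and $r^\alpha$, respectively.

We write $\ell^*$ for any bound $C\ell^n$ with an absolute exponent $n$. Finitely many such bounds occur, and $\alpha$ is chosen last so that all of them are at most $r^{1/100}$.

Apply Lemma 2.1 on $T^{+2r}$ with $M=r^{\kappa/(20p)}$. The marginals of $\Omega_1$ are denoted by $\omega_X$. Put
$$\square_x'=\square_x^{+\ell_0/3},\qquad X_x=\square_x^{+200\ell}.$$
Let $\mathcal A$ be the set of sites within distance $w$ of $T^{+w}\setminus T$. Then $|\mathcal A|\le Crw$.

**Step 1. Choice of the cuts.** Tile the plane by *blocks* of side $\ell_0$, grouped into *cells* of side $\ell$. Ring $0$ consists of the blocks meeting $T$. Ring $i$ consists of the blocks at sup-distance $i$ from ring $0$, measured in blocks.

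Choose independent uniform variables $t_Y\in[0,1]$, one for each block $Y$, and an independent uniform $t\in[\frac13,\frac23]$. For $1\le j\le m=\lfloor w/3\ell_0\rfloor$, let $U_j$ consist of the rings below $2j$ and the blocks of ring $2j$ with $t_Y<t$. Then $T\subset U_j\subset T^{+w}$. Put
$$a=r^\kappa/m,\qquad\text{so that}\qquad a^2|\mathcal A|\le Ca^2rw\le Cr^{5\kappa}.\tag{3.1}$$

Let $Y$ be a block in the cell $B$, and let $A$ be a union of blocks not containing $Y$. Define, in the state $\Omega_1$,
$$\eta(A,Y)=S(Y|A\cap B)+S(Y|B\setminus AY),$$
$$h(A,Y)=\log\big(\omega_{(A\cap B)Y}+e^{-\ell^4}\big)-\log\big(\omega_{A\cap B}+e^{-\ell^4}\big).$$
By weak monotonicity of the entropy, $\eta\ge0$.

The set $\square_x'$ meets at most four blocks, lying in at most two consecutive rings. If it meets no ring $2j$ with $1\le j\le m$, then no cut splits it, and we put $\eta_x=0$ and $h_x=0$.

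Suppose it meets ring $2j$. Then no other cut splits it. By adding to $U_j$ all the blocks of that ring that meet $\square_x'$, or by removing all of them, we obtain a set $U_x^\circ$ that does not split $\square_x'$. Go from $U_x^\circ$ to $U_j$ one block at a time. Each of these at most four steps connects some $A$ with $AY$. Let $\eta_x$ be the sum of the $\eta(A,Y)$ over the steps. Let $h_x$ be the sum of the $\pm h(A,Y)$, with the plus sign for an addition. Then $\|h_x\|\le\ell^*$.

We claim that the cuts can be chosen so that
$$\sum_x\eta_x\le C\ell_0^2\,rw\,\ell^{-\theta}.\tag{3.2}$$
Order the blocks by their ring number plus $t_Y$, and let $A_Y$ be the union of the predecessors of $Y$. The chain rule gives
$$\sum_{Y\subset B}\eta(A_Y,Y)=2S(B)_{\Omega_1}\le C\ell^{2-\theta}.$$
For $Y$ in ring $2j$, the law of $U_j\setminus Y$ has density at most $3$ relative to the law of $A_Y$. Prescribing the membership of three further blocks of that ring costs at most a factor $27$ in the density. Each block is involved for at most $C\ell_0^2$ sites $x$, and at most $Crw/\ell^2$ cells occur. Thus (3.2) holds in expectation. We fix a realization for which it holds.

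**Step 2. Two auxiliary Hamiltonians.** Let $f$ be a real Schwartz function with integral one and Fourier support in $(-\gamma/2,\gamma/2)$. Let $\tau_t$ be the dynamics of $H_1$. For $x\in T^{+r}$ put
$$\tilde V_x=\int f(t)\,\tau_t\big(V_x-\langle\Omega_1,V_x\Omega_1\rangle\big)\,dt .$$
Then $\tilde V_x\Omega_1=0$.

The same averaging leaves $H_1-E_1$ unchanged. Apply it to the sum of the remaining terms. The time derivative of that sum is the evolution of $\mathcal O(r)$ local commutators located at the boundary of $T^{+r}$. By Lemma 4.4, up to an operator of negligible norm,
$$H_1-E_1=H_{\rm out}+\sum_{x\in T^{+r}}\tilde V_x,$$
where $H_{\rm out}$ is self-adjoint and supported outside $T^{+r/2}$.

By the same lemma, $\tilde V_x$ lies within a negligible distance $\epsilon_0$ of a self-adjoint operator supported on $\square_x'$. Let $P_x$ be the spectral projection of that operator outside $[-\sqrt{\epsilon_0},\sqrt{\epsilon_0}]$. Then $\|P_x\Omega_1\|\le\sqrt{\epsilon_0}$ and $\tilde V_x\le\frac12\ell_0P_x+2\sqrt{\epsilon_0}$. Consequently
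$$H_2:=H_{\rm out}+\ell_0\sum_xP_x\ \ge\ H_1-E_1+\tfrac12\ell_0\sum_xP_x-\text{negligible}.\tag{3.3}$$

Next we add terms that test the local marginals. For a unit vector $\psi$, possibly including auxiliary systems, put
$$\delta_x(\psi)=\|\rho_{X_x}-\omega_{X_x}\|_1 .$$
Let $x\in\mathcal A$, and let $Z$ be the complement of $X_x^{+\ell^5}$. Since $X_x$ has dimension at most $e^{\ell^3}$, the clustering bound of Lemma 4.4 shows that $\omega_{X_xZ}-\omega_{X_x}\otimes\omega_Z$ has negligible trace norm.

By Uhlmann's theorem, there is an isometry $\mathcal V$, acting on $X_x^{+\ell^5}\setminus X_x$, that maps $\Omega_1$ negligibly close to a product $\chi_1\otimes\chi_2$. Here $\chi_1$ purifies $\omega_{X_x}$ and $\chi_2$ purifies $\omega_Z$. Define
$$W_x=1-\mathcal V^*\big(|\chi_1\rangle\langle\chi_1|\otimes1\big)\mathcal V .$$
Then $0\le W_x\le1$, and $\langle\Omega_1,W_x\Omega_1\rangle$ is negligible. Monotonicity of the fidelity gives
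$$\delta_x(\psi)^2\le4\langle\psi,W_x\psi\rangle\quad\text{for all }\psi .\tag{3.4}$$

With an absolute constant $c_1$, to be fixed in Step 5, put
$$H_3=H_2+\ell^{-c_1}\sum_{x\in\mathcal A}W_x .$$
By (3.3) and the min-max principle, $H_2$ and $H_3$ have negligible ground-state energies $E_2,E_3$ and gaps at least $\gamma/2$. Their ground states $\Omega_2,\Omega_3$ are negligibly close to $\Omega_1$.

**Step 3. The modular vectors are almost local.** For $x\in\mathcal A$ and a unit vector $\psi$ with marginals $\rho$, define
$$u_x=\sum_{j:\ U_j\text{ splits }X_x}\big(\log\rho_{\hat U_j}-\log\rho_{\hat U_j\setminus X_x}\big)\psi .$$
By Lemma 4.3(a), $\|u_x\|\le\ell^*$. We claim that
$$\|P_x(u_x-h_x\psi)\|^2\le C\ell_0^3\eta_x+\ell^*\delta_x^{1/2}+\text{negligible}.\tag{3.5}$$

Note first that $\|P_x\psi\|^2\le\delta_x+\text{negligible}$. By Lemma 4.3(a), $P_x$ applied to the $j$-th summand has norm at most $\ell^*\|P_x\psi\|^{1/2}$, unless ring $2j$ meets $\square_x'$. In the exceptional case, the same bound allows us to replace $\hat U_j\setminus X_x$ by $\mathsf RU_x^\circ$. What remains is the signed sum, over the steps $(A,Y)$ of Step 1, of the vectors
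$$(\log\rho_{\mathsf RAY}-\log\rho_{\mathsf RA})\psi .$$

Weak monotonicity in the state $\psi$, followed by Fannes' inequality, gives
$$S(Y|A\cap B)_\psi-S(Y|\mathsf RA)_\psi\le S(Y|A\cap B)_\psi+S(Y|B\setminus AY)_\psi\le\eta(A,Y)+\ell^*\delta_x^{1/2}.$$
We use Lemma 4.3(b), with $t=\ell_0$, to replace $\mathsf RA$ by $A\cap B$. Here $Y$ has dimension at most $e^{\ell_0^3}$. We then use Lemma 4.3(c), with $t=\ell^4$, to replace the marginals of $\psi$ by those of $\Omega_1$. This proves (3.5).

**Step 4. The counterterm.** Choose a smooth even function $\hat g$ with $\hat g(0)=0$ and $\hat g(E)=1/|E|$ for $|E|\ge\gamma/2$. Its inverse Fourier transform $g$ is real, integrable and rapidly decaying at infinity. Using the dynamics of $H_2$, form
$$\ell_0\int g(t)\,\tau_t^{H_2}(P_xh_x+h_xP_x)\,dt .$$
By Lemma 4.4 this is negligibly close to a self-adjoint operator $k_x$ supported in $\square_x^{+3\ell}$. We have $\|k_x\|\le\ell^*$, and $\langle\Omega_1,k_x\Omega_1\rangle$ is negligible. We take $k_x=0$ when $h_x=0$.

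Put $\mathcal K=\sum_xk_x$, and let $\mathcal K_x$ be the sum of the $k_y$ whose supports meet $\square_x'$. We claim that
$$\sum_{x\in\mathcal A}\|P_x(h_x-\mathcal K_x)\Omega_1\|^2\le C\ell_0^3\sum_x\eta_x+\text{negligible}.\tag{3.6}$$

For the rest of this step, all relations hold up to negligible errors. With the marginals of $\Omega_2$, define
$$\mathbf K=\sum_j\log(\rho_{U_j}+e^{-r^3}).$$
This operator has norm at most $r^4$ and commutes with $H_{\rm out}$. The regularization does not affect the action of the logarithms on $\Omega_2$. Since $P_x\Omega_2=0$, the vector $P_x$ applied to $\log\rho_U\,\Omega_2$ vanishes for each of the sets $U=U_j$ or $U_j\setminus X_x$ that does not split $\square_x'$. Hence $P_x\mathbf K\Omega_2=P_xu_x$ for $x\in\mathcal A$, where $u_x$ is formed with $\psi=\Omega_2$ and $R=1$. For the other $x$ this vector vanishes. By (3.5),
$$e_x:=\|P_x(\mathbf K-h_x)\Omega_2\|\quad\text{satisfies}\quad\sum_xe_x^2\le C\ell_0^3\sum_x\eta_x .$$

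Let
$$v=\mathbf K\Omega_2-\hat g(H_2-E_2)\,\ell_0\sum_xP_xh_x\Omega_2 .$$
Then $v=(\mathbf K-\mathcal K)\Omega_2$. Using $(H_2-E_2)\mathbf K\Omega_2=[H_2,\mathbf K]\Omega_2$, we find
$$(H_2-E_2)v=\ell_0\sum_xP_x(\mathbf K-h_x)\Omega_2 .$$
Take the scalar product with $v$ and use (3.3). This gives $\frac12\sum_x\|P_xv\|^2\le\sum_x\|P_xv\|\,e_x$, so
$$\sum_x\|P_xv\|^2\le4\sum_xe_x^2 .$$
Since $P_x\mathcal K\Omega_2=P_x\mathcal K_x\Omega_2$, the triangle inequality yields (3.6).

Now group the $k_x$ into squares of side $10\ell$, and color these squares periodically with four colors. Then $\mathcal K=\mathcal K^{(1)}+\dots+\mathcal K^{(4)}$, where each $\mathcal K^{(i)}$ is a sum of groups with disjoint supports. For $0\le b\le a$, put
$$\mathcal F_b=e^{-b\mathcal K^{(4)}/2}\cdots e^{-b\mathcal K^{(1)}/2},\qquad\mathcal G_b=\mathcal F_b^*\mathcal F_b .$$
Conjugation by $\mathcal G_b$ enlarges supports by at most $150\ell$. The product is palindromic, so for $\|O\|\le1$ with support of diameter at most $\ell^*$,
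$$\mathcal G_bO\mathcal G_b^{-1}=O-b[\mathcal K,O]+\tfrac{b^2}2[\mathcal K,[\mathcal K,O]]+\mathcal O(a^3\ell^*).\tag{3.7}$$

**Step 5. Energy of the optimal state.** Put $R=\lceil e^{S(T)_{\Omega_3}-D}\rceil$. Let $\Phi(b)$ and $\phi$ be the maximum and the optimal state of Sect. 2.2 for $\Psi=\mathcal G_b\Omega_3$, with all weights equal to $b$. From now on $\delta_x$ and $u_x$ refer to $\phi$. Define
$$d(O)=\langle O\rangle-\operatorname{Re}\langle\!\langle\mathcal G_bO\mathcal G_b^{-1}\rangle\!\rangle .$$
By Lemma 2.2,
$$\langle H_3\rangle-E_3=\sum_{x\in\mathcal A}\big(\ell_0\,d(P_x)+\ell^{-c_1}d(W_x)\big).\tag{3.8}$$

*A rough bound.* Expand with (3.7) and Lemma 4.1(a). The terms of first order in $b$ are imaginary, so $|d(P_x)|$ and $|d(W_x)|$ are at most $a^2\ell^*$. By (3.1), we can fix $c_1$ so that the $W_x$ contribute at most $1/\ell$ to (3.8). The whole sum is at most $\ell^*$. Hence (3.4) gives $\sum_{x\in\mathcal A}\delta_x^2\le\ell^*$. By Hölder's inequality,
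$$a\sum_{x\in\mathcal A}\delta_x\le\ell^*,\qquad a^2\sum_{x\in\mathcal A}\delta_x^{1/4}\le\ell^*r^{-1/4}.\tag{3.9}$$

*The cancellation.* Write $P=P_x$, $u=u_x$ and $k=\mathcal K_x$. Let $\simeq$ denote equality up to
$$\mathcal O\big(a^2\ell^*(a+\|P\phi\|^{1/2})\big)+o(1).$$
We treat the three terms of (3.7) in turn.

At most one cut $j$ splits the support of $P$. Let $\xi(z)$ be the function of Lemma 4.3(a) for the sets $\hat U_j\setminus X_x\subset\hat U_j$. Then $\langle\!\langle P\rangle\!\rangle=\langle\xi(b),P\xi(-b)\rangle+o(1)$. The vector $\xi'(0)$ is the $j$-th summand of $u$, and the other summands are controlled by Lemma 4.3(a). Taylor expansion gives
$$\operatorname{Re}\langle\!\langle P\rangle\!\rangle\simeq\langle P\rangle-b^2\|Pu\|^2 .$$
This also holds if no cut splits the support.

The operator $O=[\mathcal K,P]=[k,P]$ is anti-self-adjoint and supported in $X_x$, so it commutes with $\log\rho_{\hat U_j\setminus X_x}$. Lemma 4.1(a) gives
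$$-b\operatorname{Re}\langle\!\langle O\rangle\!\rangle\simeq-b^2\sum_j\langle[\log\sigma_j,O]\rangle\simeq-2b^2\operatorname{Re}\langle u,O\phi\rangle\simeq2b^2\operatorname{Re}\langle Pu,Pk\phi\rangle ,$$
where $j$ runs over the cuts that split $X_x$.

In the double commutator, only $\ell^*$ terms of $\mathcal K$ occur, and those not contained in $k$ commute with $P$. Every product in which $P$ can be moved next to $\phi$ is an error term. Hence
$$\tfrac{b^2}2\operatorname{Re}\langle\!\langle[\mathcal K,[k,P]]\rangle\!\rangle\simeq-b^2\|Pk\phi\|^2 .$$

The three contributions form a square:
$$d(P_x)\simeq b^2\|P_x(u_x-\mathcal K_x\phi)\|^2 .\tag{3.10}$$
The operator $P_x(h_x-\mathcal K_x)$ is supported in $X_x$. Therefore
$$\|P_x(u_x-\mathcal K_x\phi)\|^2\le2\|P_x(u_x-h_x\phi)\|^2+2\|P_x(h_x-\mathcal K_x)\Omega_1\|^2+\ell^*\delta_x .$$
Insert this in (3.8), and use (3.1), (3.2), (3.5), (3.6) and (3.9). For small $\varepsilon$, uniformly in $0<b\le a$,
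$$\langle H_3\rangle-E_3\le C\ell_0^6\,r^{5\kappa}\ell^{-\theta}+\ell^*r^{-1/4}+\ell^{-1}\le r^{-2\kappa}.\tag{3.11}$$

**Step 6. Upper bound on $\Phi(a)$.** Until the end of the proof, entropies without a subscript refer to $\Omega_3$. Lemma 4.2 applies to $H_3$ and the sets $T$, $U_j$ and $U_j\setminus T$. Indeed, each of these sets splits at most $r\ell^*$ terms.

The marginal of $\phi$ on $\mathsf R'$ is maximally mixed. By (3.11), the gap and Uhlmann's theorem, $\phi$ is therefore within $Cr^{-\kappa}$ of $\Omega_3\otimes\xi$ for some maximally entangled $\xi$. By Lemma 4.2(ii), the eigenvalues of $\rho_{\hat U_j}$ above $e^{-S(U_j)-\log R+D}$ have total weight at most $Cr^{-2\kappa}$.

The set $U_j$ is a rectangle with sides at most $3r$, together with at most $Cr\ell_0$ further sites. So $S(U_j)+\log R\le Cs(r)+Cr\ell_0$, and we obtain
$$S(\hat U_j)_\phi\ge S(U_j)+S(T)-Cr^{-\kappa}(s(r)+r).\tag{3.12}$$

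By Lemma 2.2(i), all maximizers lie in a compact set of invertible matrices that does not depend on $b$. Hence $\Phi$ is Lipschitz and $\Phi(0)=0$. For almost every $b$, the derivative $\Phi'(b)$ is the partial derivative of (2.1) at a maximizer. The $\varepsilon$-term contributes a negative amount, so
$$\Phi'(b)\le-2\sum_jS(\hat U_j)_\phi+2\operatorname{Re}\langle\!\langle\mathcal G_b'\mathcal G_b^{-1}\rangle\!\rangle+o(1).$$

The operator $\mathcal G_b'\mathcal G_b^{-1}$ equals $-\mathcal K$ plus at most $C|\mathcal A|$ local terms of norm $a\ell^*$. Also, $|\langle k_x\rangle|\le\ell^*\delta_x+\text{negligible}$. By Lemma 4.1(a), (3.1) and (3.9), its contribution is at most $\ell^*/a$ in absolute value. Integrating and using (3.12), we get
$$\Phi(a)\le-2a\sum_j\big(S(U_j)+S(T)\big)+C(s(r)+r).\tag{3.13}$$

The rough bound of Step 5 and the last estimate apply equally when there are no filters, and also with $\mathcal F_b$ in place of $\mathcal G_b$. Integration in $b$ then gives
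$$\big|\log\|\mathcal G_a\Omega_3\|\big|+\big|\log\|\mathcal F_a\Omega_3\|\big|\le\ell^*.\tag{3.14}$$

**Step 7. Lower bound on $\Phi(a)$.** Let $\Pi_T$ and $\Pi_j$ be the projections of Lemma 4.2(i) for $T$ and $U_j\setminus T$. Put $\chi=\Pi_m\cdots\Pi_1\mathcal G_a\Omega_3$. By (3.14),
$$\|\chi\|\le e^{\ell^*},\qquad|\langle\Omega_3,\chi\rangle|\ge\|\mathcal F_a\Omega_3\|^2-m\zeta e^{\ell^*}\ge e^{-\ell^*}.$$

Let $\nu_1\ge\nu_2\ge\dots$ and $t_1,t_2,\dots$ be the eigenvalues and eigenvectors of the marginal of $\chi$ on $T$. Let $\Pi$ project onto $t_1,\dots,t_{R-1}$. Both parts of Lemma 4.2 give
$$|\langle\Omega_3,\chi\rangle|\le2\zeta\|\chi\|+\|\Pi_T(1-\Pi)\chi\|\le2\zeta\|\chi\|+\big(e^{S(T)+D}\nu_R\big)^{1/2}.$$
Therefore $\nu_R\ge e^{-S(T)-2D}$.

Take $\beta=R^{-1/2}\sum_{k\le R}e_k\otimes t_k$ on $\mathsf RT$, and use the trial matrices $\sigma_j=|\beta\rangle\langle\beta|\otimes\Pi_j/\operatorname{Tr}\Pi_j$. Then
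$$\Gamma^*\Gamma=R^{-1}\prod_j(\operatorname{Tr}\Pi_j)^{-2a}\,\operatorname{diag}(\nu_1,\dots,\nu_R).$$
It follows that
$$\Phi(a)\ge-2a\sum_jS(U_j\setminus T)-2S(T)-Cr^\kappa D .\tag{3.15}$$

Compare (3.13) with (3.15), and recall that $am=r^\kappa$. This gives
$$\frac1m\sum_j\big(S(T)+S(U_j)-S(U_j\setminus T)\big)\le Cr^{-\kappa}(s(r)+r).$$
By Fannes' inequality and Lemma 2.1, replacing $\Omega_3$ by $\Omega$ changes each entropy by at most $2$. In the state $\Omega$, each summand equals $I(T:U_j^c)$, which is at least $I(T:(T^{+w})^c)$. $\square$

We now derive the main result.

**Theorem 3.2.** *Under (A1)–(A3), $S(A)\le C|\partial A|$ for every finite $A\subset\mathbb Z^2$.*

*Proof.*

*Rectangles.* Let $U$ be a rectangle with sides at most $r$, and let $T$ be obtained by removing a frame of width $\lceil w\rceil$. The set $T$ may be empty. Then $S(U)\le S(U\setminus T)+I(T:U^c)$, and the frame is a union of at most $Cr/w$ rectangles with sides at most $w$. Theorem 3.1 gives
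$$s(r)\le C\frac rw\,s(w)+Cr^{-\kappa}(s(r)+r).$$
For large $r$ this implies $s(r)/r\le C(s(w)/w+1)$. After $\mathcal O(\log\log r)$ iterations we get $s(r)\le Cr(\log r)^C$. Using Theorem 3.1 once more, for every rectangle $T$ with sides at most $r$,
$$s\big(50r^{1-\kappa}\big)+I\big(T:(T^{+r^{1-\kappa}})^c\big)\le Cr^{1-\kappa/2}.\tag{3.16}$$

*Reduction to one contour.* By subadditivity we may assume that $A$ is connected. By purity and subadditivity, $S(A)$ is at most the sum of the entropies of the components of $A^c$. We replace the infinite component by its complement. Each of the resulting finite sets is connected and has connected complement, and their boundaries partition $\partial A$. So we may assume that $\partial A$ is dual to a single closed curve, of length $n=|\partial A|$.

*Decomposition of $A$.* Identify sites with unit squares, and fix a large power of two $r_0$. Consider the maximal dyadic squares $Q$, of side $r_Q\ge r_0$, whose concentric triples lie in $A$. They have the following properties.

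- Each $Q$ lies within distance $Cr_Q$ of the curve, so at most $Cn/r$ of them have side $r$.
- At most $Cr_0^2n$ sites of $A$ are left uncovered.
- The sides of two touching squares differ by a factor of at most two.

Call the corners of these squares *vertices*, and call the boundary segments between consecutive vertices *edges*. Each square has at most eight vertices and eight edges on its boundary. Put $b_Q=\lceil r_Q^{1-\kappa}\rceil$. We partition $A$ into three sets.

- $A_0$ consists of the uncovered sites and, around each vertex $v$, the square of half-width $20\max_{Q\ni v}b_Q$. For large $r_0$, these squares are disjoint and lie in $A$.
- $A_1$ is a union of tiles, one for each $Q$. The tile consists of the sites of $Q\setminus A_0$ at distance greater than $b_Q$ from $Q^c$.
- $A_2$ consists of the remaining sites. Each lies along exactly one edge, and those along a given edge form one tile.

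Associate with an edge its larger adjacent square $Q$. Then every tile is contained in a rectangle with sides at most $r_Q$ whose $b_Q$-neighbourhood lies in $A$ and misses all other tiles of the same family. For $A_1$ this is immediate. For $A_2$ it holds because the tile lies within $b_Q$ of its edge and at least $20b_Q$ from the endpoints, while nearby tiles extend at most $2b_Q$ from their own edges.

*Cancellation.* By purity, $S(A_1A^c)=S(A_0A_2)\le S(A_0)+S(A_2)$. The same holds with the indices $1$ and $2$ exchanged. Adding the two inequalities gives
$$2S(A)\le2S(A_0)+I(A_1:A^c)+I(A_2:A^c).$$
By the chain rule, $I(A_i:A^c)$ is at most the sum, over the tiles of $A_i$, of the mutual information between a tile and the union of $A^c$ with the earlier tiles. These terms are bounded by (3.16), and so are the entropies of the vertex squares. Hence
$$S(A)\le Cr_0^2\,n+C\sum_{r=2^k\ge r_0}\frac nr\,r^{1-\kappa/2}\le Cn .\qquad\square$$

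## 4 Some Technical Lemmas

All spaces in this section are finite-dimensional.

**Lemma 4.1.** *Let $\phi$ be a unit vector, and let $U_1\subset\dots\subset U_n$. Let $\sigma_j$ be an invertible operator on $U_j$ that commutes with $\rho_{U_j}$ and satisfies $\sigma_j\ge\rho_{U_j}$ and $\operatorname{Tr}\sigma_j\le2$. Put*
$$f(z)=\langle\phi,\sigma_n^z\cdots\sigma_1^z\,O\,\sigma_1^{-z}\cdots\sigma_n^{-z}\phi\rangle .$$

*(a) If the support of $O$ has dimension $d$, then $|f(z)|\le e\|O\|$ for $|z|\le(4n\log2d)^{-1}$.*

*(b) Let $n=1$ and $O=V_x$. Put $\mu=\sum_{y\in\square_x}\langle\phi,N_y^\nu\phi\rangle$, where $\nu=32p+36$. Then $|f(z)|\le C\mu^{1/4}$ for $|z|\le1/4$.*

Cauchy's estimates then control the Taylor remainders of $f$. For self-adjoint $O$, the derivative $f'(0)=\sum_j\langle[\log\sigma_j,O]\rangle$ is imaginary. Scalar factors cancel in $f$, so the lemma applies to the filters of Lemma 2.2.

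*Proof.* Consider first a single cut and a product operator $O_1\otimes O_2$. View $\phi$ as a matrix with $\phi\phi^*=\rho$. Then
$$\big|\operatorname{Tr}\big(\phi^*\sigma^{1/2}O_1\sigma^{-1/2}\phi\,O_2^{T}\big)\big|\le\|\phi^*\sigma^{1/2}\|_1\,\|\sigma^{-1/2}\phi\|\,\|O_1\|\|O_2\|\le2\|O_1\|\|O_2\|.\tag{4.1}$$
The same bound holds with the exponents reversed.

(a) Give each $\sigma_j$ its own exponent $z_j$. For imaginary exponents, $|f|\le\|O\|$.

Now let $\operatorname{Re}z_j=\pm\frac12$ for one index $j$, with the other exponents imaginary. The outer unitaries, moved onto $\phi$, leave its marginal on $U_j$ unchanged. The inner unitaries act within $U_j$, so the conjugated operator is still a sum of at most $d^2$ products across that cut, each of norm at most $\|O\|$. By (4.1), $|f|\le2d^2\|O\|$.

By the three-lines theorem, $\log\sup_y|f(x+iy)|$ is convex in $x\in\mathbb R^n$. On the diagonal this gives
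$$|f(z)|\le(2d^2)^{2n|\operatorname{Re}z|}\|O\|\qquad\text{for }|\operatorname{Re}z|\le\tfrac1{2n},$$
which implies (a).

(b) Expand $V_x$ in matrix units of the occupation basis. At most $8k^7$ of them have largest index $k$, and their coefficients are at most $Jk^{8p}$.

For imaginary $z$, the vector $\sigma^{-z}\phi$ has the same one-site marginals as $\phi$. By Markov's inequality, such a matrix unit therefore contributes at most $(\mu k^{-\nu})^{1/2}$. On the lines $\operatorname{Re}z=\pm\frac12$ it contributes at most $2$, by (4.1). By the three-lines theorem, it contributes at most $2(\mu k^{-\nu})^{1/4}$ for $|\operatorname{Re}z|\le\frac14$. Since $\sum_kk^{7+8p-\nu/4}<\infty$, the claim follows. $\square$

The next lemma is the tail bound of [OA, Sect. 3]. See [AHS] for an earlier version and [AS] for the doubling argument.

**Lemma 4.2.** *Let $\Psi$ be the unique ground state of a Hamiltonian with gap at least $\gamma/2$. Suppose that the terms split by $U$ have total norm at most $\mathcal J$ and supports of dimension at most $e^\lambda$, with $\lambda\ge1$. Assume*
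$$\varsigma:=\lambda(1+\mathcal J/\gamma)^{1/2}\le r^{0.55},$$
*and put $S=S(U)_\Psi$. Then, for large $r$:*

*(i) there is a projection $\Pi_U$ on $U$, of rank at most $e^{S+D}$, with $\|(1-\Pi_U)\Psi\|\le\zeta$;*

*(ii) every projection $\Pi$ on $U$ of rank at most $e^{S-D}$ satisfies $\|\Pi\Psi\|\le\zeta$.*

*Statement (ii) also holds for $\Psi\otimes\xi$ and $\mathsf RU$, with $S+\log R$ in place of $S$, if $\xi$ is maximally entangled.*

*Proof.* Let $\rho$ be the marginal of $\Psi$ on $U$, and put $Z(z)=\operatorname{Tr}\rho^{1+z}$. For real $|z|\le c/\varsigma$, consider $\phi=Z(2z)^{-1/2}\rho^z\Psi$. Let $\sigma$ be the marginal of $\phi$, extended by a small positive constant on its kernel. Then $\phi$ is proportional to $\sigma^{z/(1+2z)}\Psi$.

The arguments for Lemma 2.2(ii) and (iii) apply. Together with Lemma 4.1(a), they bound the excitation energy of $\phi$ by $Cz^2\lambda^2\mathcal J$. Therefore
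$$Z(z)^2/Z(2z)=|\langle\Psi,\phi\rangle|^2\ge1-Cz^2\varsigma^2 .$$
Iterating this under $z\mapsto z/2$ gives $\log Z(z)\le-zS+Cz^2\varsigma^2$. By Markov's inequality, the eigenvalues of $\rho$ outside $[e^{-S-D/2},e^{-S+D/2}]$ have total weight at most $Ce^{-cD/\varsigma}$.

This proves (i). It also gives $\operatorname{Tr}\Pi\rho\le Ce^{-cD/\varsigma}+e^{-D/2}$, which proves (ii). Tensoring with $\xi$ only divides all eigenvalues by $R$. $\square$

**Lemma 4.3.** *Let $\phi$ be a unit vector, let $A$ and $Y$ be disjoint, and let $d$ be the dimension of $Y$. Put*
$$u(A,Y)=(\log\rho_{AY}-\log\rho_A)\phi .$$

*(a) The function $\xi(z)=\rho_A^{-z}\rho_{AY}^z\phi$ satisfies $\|\xi(z)\|\le d^{|\operatorname{Re}z|}$ for $|\operatorname{Re}z|\le\frac12$, and $\xi'(0)=u(A,Y)$. If $P$ is a projection whose support is split neither by $A$ nor by $AY$, then*
$$\|Pu(A,Y)\|\le C\log(2d)\,\|P\phi\|^{1/2}.$$

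*(b) Let $A_0\subseteq A$ and $\eta=S(Y|A_0)_\phi-S(Y|A)_\phi$. For $t\ge1$,*
$$\|u(A,Y)-u(A_0,Y)\|^2\le C\eta\,(t+\log d)+Ce^{-t}.$$

*(c) For every density matrix $\omega$ on $Y$ and every $t\ge1$,*
$$\big\|\big(\log\rho_Y-\log(\omega+e^{-t})\big)\phi\big\|^2\le Ct^2\big(\|\rho_Y-\omega\|_1+de^{-t}\big).$$

*Proof.* (a) Put $Z=(AY)^c$ and $\Delta=\rho_A\otimes\rho_Z^{-1}$. Then $\xi(z)=\Delta^{-z}\phi$. We have
$$\|\Delta^{1/2}\phi\|^2\le\operatorname{Tr}(\rho_A\otimes1_Y)=d .$$
Exchanging $A$ and $Z$ gives $\|\Delta^{-1/2}\phi\|^2\le d$.

For imaginary $z$, the vector $\xi(z)$ has the same marginals as $\phi$ on each of $A$, $Y$ and $Z$. Hence $\|P\xi(z)\|=\|P\phi\|$ there. The three-lines theorem and Cauchy's estimate give the assertions.

(b) By continuity we may assume that $\rho=\rho_{AY}$ is invertible. Identify $\phi$ with $\rho^{1/2}$ in the Hilbert–Schmidt space. Then $\Delta$ acts as $X\mapsto\rho_AX\rho^{-1}$. Define $\phi_0$ and $\Delta_0$ in the same way for $A_0Y$. The isometry $\mathcal V(X\phi_0)=X\phi$ satisfies $\mathcal V^*\Delta\mathcal V=\Delta_0$.

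Following [CV], put
$$w_s=(\Delta+s)^{-1}\phi-\mathcal V(\Delta_0+s)^{-1}\phi_0 .$$
Then
$$s\|w_s\|^2\le\langle w_s,(\Delta+s)w_s\rangle=\langle\phi,(\Delta+s)^{-1}\phi\rangle-\langle\phi_0,(\Delta_0+s)^{-1}\phi_0\rangle .$$
The integral representation of the logarithm yields
$$\int_0^\infty s\|w_s\|^2\,ds\le\eta,\qquad\int_0^\infty w_s\,ds=u(A,Y)-u(A_0,Y).$$
By the bounds in (a), $\|w_s\|\le2\sqrt d\,\min(s^{-1/2},s^{-3/2})$.

Put $\tau=de^t$. The range $s\notin[\tau^{-1},\tau]$ contributes at most $8e^{-t/2}$ to the second integral. By the Cauchy–Schwarz inequality, the rest contributes at most $(2\eta\log\tau)^{1/2}$.

(c) For $0\le x\le1$ and $e^{-t}\le y\le2$, one has $\sqrt x\,|\log(x/y)|\le Ct\,|\sqrt x-\sqrt y|$. Expand in the eigenbases of $\rho_Y$ and $\omega$. The left side of (c) is then at most
$$Ct^2\,\big\|\rho_Y^{1/2}-(\omega+e^{-t})^{1/2}\big\|_2^2 .$$
The Powers–Størmer inequality completes the proof. $\square$

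Finally we record the Lieb–Robinson and exponential clustering bounds [HK, NS] in the form used above.

**Lemma 4.4.** *Let $\tilde H$ be the sum of an arbitrary self-adjoint operator supported outside a set $\mathcal B$, and of local terms, at most one per site, with diameter at most $\varrho$ and norm at most $g$. Take $\varrho,g\ge1$ and put $v=Cg\varrho^5$. Let $O$ be supported on $X$, with $X^{+d}\subseteq\mathcal B$, and let $O'$ be supported outside $X^{+d}$. Then*
$$\|[\tau_t(O),O']\|\le C|X|\,\|O\|\|O'\|\,e^{(v|t|-d)/\varrho}.$$
*This has two consequences.*

- *Let $f$ be integrable and rapidly decaying at infinity. Suppose that $d/v\ge r^c$, and that $|X|$ and $\|O\|$ are polynomially bounded in $r$. Then $\int f(t)\tau_t(O)\,dt$ is negligibly close to an operator supported on $X^{+d}$.*
- *If $\tilde H$ has a unique ground state and a gap at least $\gamma/2$, then the connected ground-state correlation of $O$ and $O'$ is at most $C(vd|X|)^C\|O\|\|O'\|e^{-cd/v}$.*

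The operator outside $\mathcal B$ does not affect the usual proof of the commutator bound, which follows chains of overlapping terms only until they leave $X^{+d}$. The two consequences use only that bound and the gap. In Sect. 3 we have $v\le C\ell_0^{2/5}$ for $H_1$ and $v\le C\ell_0^6\le\ell^{1/2}$ for $H_2$.

## A Appendix A

We verify (A3) for the examples of Sect. 1.2. Stronger tail bounds are proved in [KK], and our argument for crystals follows theirs.

**Bose–Hubbard model.** The unique ground state has a definite particle number, so it lies in $\mathcal S$. Put $\bar m_k=\max_x\langle(n_x+1)^k\rangle$. Use the ground-state inequality $\langle b_x^{*k}[H,b_x^k]\rangle\ge0$, together with
$$[n_x^2,b_x^k]=-(2kn_x+k^2)\,b_x^k,\qquad[b_x^*b_y,b_x^k]=-k\,b_x^{k-1}b_y .$$
With Hölder's inequality this gives
$$\langle n_x(n_x-1)\cdots(n_x-k)\rangle\le C_k\bar m_k,$$
and hence $\bar m_{k+1}\le C_k\bar m_k$. Since $\bar m_1^2\le\bar m_2\le C_1\bar m_1$, all moments are bounded.

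**Crystals.** The ground state is a real, even Schwartz function. So $q=q_x$ and $\pi=-i\partial_{q_x}$ have mean zero. For a symmetric polynomial $B$ in $q$ and $\pi$, the gap gives
$$\gamma\big(\langle B^2\rangle-\langle B\rangle^2\big)\le\tfrac12\langle[B,[H,B]]\rangle .$$

For $B=q^k$, the right side equals $k^2\langle q^{2k-2}\rangle$. Also $\langle q^k\rangle^2\le\langle q^{2k-2}\rangle\langle q^2\rangle$ for $k\ge2$. Induction bounds all moments of $q$.

For $B=\pi^k$, the right side is a finite sum of terms $\langle\pi^i\Omega,g(q)\pi^j\Omega\rangle$ with $i,j<k$. Here $g$ is a polynomial in boundedly many coordinates. Integration by parts and the moment bounds for $q$ give, for $j<k$ and every $\epsilon>0$,
$$\|g\,\pi^j\Omega\|\le\epsilon\|\pi^k\Omega\|+C_\epsilon .$$
The same induction therefore bounds all moments of $\pi$. These two families of bounds control all moments of $N_x=\frac12(\pi^2+q^2+1)$.
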